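\documentclass[11pt]{article}
\usepackage[hscale=0.8,vscale=0.8]{geometry}
\usepackage{amsmath,amssymb,amsthm,bm}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\bu}{\bm{u}}
\newcommand{\bv}{\bm{v}}
\newcommand{\bz}{\bm{z}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{A flux-mortar method for planar random matching\\ and the Ajtai--Koml\'os--Tusn\'ady constant}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The flux-mortar method of Boon, Gl\"aser, Helmig, and Yotov builds a mass conservative flux from local Neumann problems. We apply it on a hierarchy of scales to the optimal matching of random points in the plane. Ajtai, Koml\'os, and Tusn\'ady showed that the shortest matching between two samples of $n$ uniform points in the unit square has length of order $\sqrt{n\log n}$. We prove that the ratio converges and we identify the limit. More generally, we find the sharp constant for every power $p\ge 1$ of every norm, for densities on a polygon that are bounded above and below. For $p=1$ we treat all compactly supported distributions. The upper bound comes from a flux whose local conductivity tensors are selected by the coarser scales, and the lower bound from a dual construction of a pressure. The constant is the value of a control problem for planar martingales. For the Euclidean norm it is given by an ordinary differential equation.
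\end{abstract}

\section{Introduction}

In the flux-mortar method \cite{BGHY1,BGHY2}, subdomains communicate through the normal flux on their interfaces. This variable is extended into the subdomains by local Neumann problems, and a coarse problem balances the mass among them. In \cite{BGHY2} the method is developed for Darcy flow with full conductivity tensors and with mortars that may be much coarser than the subdomain grids. Its dual couples the subdomains through the pressure \cite{ACWY}, and both forms go back to \cite{GW}. The property that we exploit is that the assembled flux conserves mass whatever conductivities are used in the local problems. Since a conservative flux bounds a transportation cost, the conductivities can be treated as control variables.

We use this observation for the random matching problem. Let $X_i,X_i'$, $i\ge1$, be independent uniform points in the unit square. Ajtai, Koml\'os, and Tusn\'ady \cite{AKT} proved that $\min_\pi\sum_{i\le n}|X_i-X'_{\pi(i)}|$, with the minimum over permutations, is of order $\sqrt{n\log n}$. Whether the normalized cost has a limit is a long-standing question, see \cite[Section~4.3]{T14} and \cite{AST}. For the squared Euclidean distance, the constant was predicted in \cite{CLPS} by linearizing the Monge--Amp\`ere equation, and the prediction was proved by Ambrosio, Stra, and Trevisan \cite{AST}. That result was refined in \cite{AG} and extended to H\"older continuous densities in \cite{AGT}, following a conjecture of \cite{BC}. For other powers $p>1$, the cost on the torus is related in \cite{AVT} to the energy of a nonlinear Poisson equation, but the limit of this energy is not determined. In three or more dimensions, the limit for uniform points in a cube exists by subadditivity \cite{BB,GT}. That argument does not apply in the plane, where all scales contribute equally. To our knowledge, the existence of the planar limit has remained open for every $p\ge1$ other than $p=2$.

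In this paper we settle the question for all $1\le p<\infty$. For the problem of \cite{AKT} the result reads
\begin{equation}\label{eq:intro}
\frac{1}{\sqrt{n\log n}}\,\min_\pi\sum_{i=1}^n|X_i-X'_{\pi(i)}|\ \longrightarrow\ \frac{\kappa_1}{\sqrt{4\pi}}\quad\text{in }L^1,
\qquad \kappa_1=\lim_{r\to\infty}\frac{r}{y(r)},
\end{equation}
where $y$ is the convex solution of $4y'y''=r(y-ry')^2$ with $y(0)=1$, $y'(0)=0$. Numerically, the limit in \eqref{eq:intro} is about $0.340$.

The mechanism is the following. A local Darcy problem with conductivity $A$ and a white noise source produces a flux whose covariance is proportional to $A/\sqrt{\det A}$. On each scale we can therefore choose the shape of the covariance, but not its determinant. The flux at a typical point, regarded as a function of the logarithm of the scale, becomes a controlled martingale. In the same way, local Dirichlet problems produce a pressure whose gradient is a controlled martingale. Convex duality shows that the two constructions give the same constant.

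Several ingredients have precedents. Recursive subdivision, and test functions that are built scale by scale and stopped when their gradient becomes large, are used in \cite{AKT,T14} to find the order of the cost. Bounding the cost by a flux is central in \cite{AST,GT}. Martingales indexed by the logarithm of the scale appear in other critical problems \cite{CMOW,DG}, and a related variational problem for curves is homogenized scale by scale in \cite{OPW}. From \cite{BGHY2} we take the flux-mortar construction, in its lowest order form on matching grids. We do not need the multipoint quadrature rule.

We make three contributions. First, we prove in Theorem~\ref{thm:main} that the normalized cost converges for every $p\ge1$, every norm, and every measurable density on a polygon that is bounded above and below. This covers both the matching of two samples and the distance from one sample to its law. Second, for $p=1$ we allow any compactly supported law, including singular ones, in Theorem~\ref{thm:general}. Third, we evaluate the constant for the Euclidean norm in Theorem~\ref{thm:ode}. For $p\ne2$ it is strictly smaller than the Gaussian value obtained with an isotropic conductivity.

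Section~\ref{sec:model} states the problem and defines the constant. The hierarchical method is described in Section~\ref{sec:method} and analyzed in Section~\ref{sec:analysis}. Section~\ref{sec:general} treats general distributions, Section~\ref{sec:constant} evaluates the constant, and Section~\ref{sec:conclusions} concludes.

\section{Model problem}\label{sec:model}

Let $\Omega\subset\R^2$ be a bounded, connected Lipschitz polygon. Let $\mu=\rho\,dx$ be a probability measure on $\Omega$, where $\rho$ is measurable and
\begin{equation}\label{eq:rho}
0<\rho_{\min}\le\rho\le\rho_{\max}<\infty .
\end{equation}
We fix a norm $|\cdot|_c$ on $\R^2$ with dual norm $|\cdot|_*$, and an exponent $1\le p<\infty$ with conjugate $q\in(1,\infty]$.

The Euclidean norm and the area are both denoted by $|\cdot|$. For $G\subset\R^2$ we write $(\cdot,\cdot)_G$ and $\|\cdot\|_G$ for the inner product and norm of $L^2(G)$. For a random variable $Z$ we set $\|Z\|_{L^m}:=(\E|Z|^m)^{1/m}$, and for matrices $A:H:=\tr(A^TH)$. The relation $a\lesssim b$ means $a\le Cb$, with $C$ independent of the sample size $n$ and of the level, triangle, and point under consideration. The constant may depend on the data above, on the order of a moment, and on the control fixed in Section~\ref{sub:method}. We identify densities with measures.

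The Wasserstein distance between two probability measures is defined by
\[
W_p(\alpha,\beta)^p:=\min_\pi\int|x-x'|_c^p\,d\pi(x,x'),
\]
where $\pi$ ranges over their couplings. Let $X_i,X_i'$, $i\ge 1$, be independent with law $\mu$. We consider $s=1$ or $s=2$ samples and set
\[
\mu_n:=\frac1n\sum_{i=1}^n\delta_{X_i},\qquad
\mu_n':=\mu\ \text{ if }s=1,\qquad
\mu_n':=\frac1n\sum_{i=1}^n\delta_{X'_i}\ \text{ if }s=2 .
\]
The problem is to find the asymptotics of $W_p(\mu_n,\mu_n')$. For $s=2$, Birkhoff's theorem gives $nW_p(\mu_n,\mu_n')^p=\min_\pi\sum_i|X_i-X'_{\pi(i)}|_c^p$.

Fluxes enter through the following standard inequality \cite{BeBr}. Let $\alpha,\beta$ be probability densities with $\alpha+\beta$ bounded away from zero on $\Omega$. Let $\bu$ be a bounded field that vanishes outside $\Omega$ and satisfies $\nabla\cdot\bu=\alpha-\beta$ in the sense of distributions on $\R^2$. Then
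\begin{equation}\label{eq:BB}
W_p(\alpha,\beta)\le\int_0^1\Big(\int_\Omega|\bu|_c^p\,\alpha_t^{1-p}\Big)^{1/p}dt,\qquad \alpha_t:=(1-t)\alpha+t\beta .
\end{equation}
For any norm, this follows from Minkowski's inequality and the superposition principle \cite[Theorem~8.2.1]{AGS}. On compact subintervals of $(0,1)$, that principle represents $\alpha_t$ as the law of a random integral curve of the bounded velocity $\bu/\alpha_t$.

We next define the limit. Let $B$ be a standard planar Brownian motion with its natural filtration. Let $\cS$ be the set of symmetric positive definite $2\times2$ matrices with determinant at least one, which is closed and convex. Let $\cS_1\subset\cS$ consist of the matrices with determinant one. We set
\begin{equation}\label{eq:kappa}
\kappa_p:=\inf\bigg\{\Big(\E\Big|\int_0^1\sigma_t\,dB_t\Big|_c^p\Big)^{1/p}:\ \sigma\text{ bounded, predictable, }\cS\text{-valued}\bigg\},
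\qquad J:=\int_\Omega\rho^{1-p/2}.
\end{equation}

The method uses controls of a special form. For an integer $N$ and a path $b:[0,1]\to\R^2$, let $\Delta_l:=b(l/N)-b((l-1)/N)$. An \emph{elementary control} is given by bounded Borel matrix-valued functions $\theta^1,\dots,\theta^N$ through
\[
\theta(t,b):=\theta^l(\Delta_1,\dots,\Delta_{l-1}),\qquad (l-1)/N<t\le l/N .
\]
It is \emph{simple} if each $\theta^l$ is continuous almost everywhere and takes finitely many values, all invertible. The integral $(\theta\cdot b)(t):=\int_{(0,t]}\theta(t',b)\,db(t')$ is a finite sum. For a simple control, both $\theta\cdot b$ and
\begin{equation}\label{eq:D}
D(b):=2\int_0^1|\det\theta(t,b)|^{1/2}\,dt
\end{equation}
are continuous in $b$, for the uniform topology, at almost every Brownian path.

\section{Hierarchical method}\label{sec:method}

We introduce the subdomains and the sources, then the local problems, and finally the recursion that links the levels. Throughout, $n$ is large.

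\subsection{Subdomain discretization}

Fix a triangulation $\cT_0$ of $\Omega$ and let $M:=\lceil\log\log n\rceil$. We obtain $\cT_{k+1}$ by dividing each $Q\in\cT_k$ into $M^2$ congruent triangles with sides parallel to those of $Q$. These are the \emph{subdomains} of $Q$. Each triangle of $\cT_k$ is the image of a triangle of $\cT_0$ under a map $x\mapsto x_0\pm M^{-k}x$.

Let $L$ be the largest integer such that
\begin{equation}\label{eq:L}
M^{2(L+1)}\le n(\log n)^{-d}.
\end{equation}
We take $d=\frac12$ for the upper bound and $d=2$ for the lower bound. In both cases $2L\log M\sim\log n$, and every fixed power of $M$ is $o(L)$. We set
\begin{equation}\label{eq:an}
\ell:=\frac{\log M}{4\pi},\qquad a_n:=\Big(\frac{s\ell L}{n}\Big)^{1/2}\sim\Big(\frac{s\log n}{8\pi n}\Big)^{1/2}.
\end{equation}
Since $\ell\to\infty$, we have $\sqrt{L/n}=o(a_n)$.

Let $P_k$ be the $L^2$-projection onto piecewise constants on $\cT_k$ and let $\rho_k:=P_k\rho$. Since $M\to\infty$, we have $\sup_{k\ge1}\|\rho_k-\rho\|_\Omega\to0$. Let $\cF_k$ be the $\sigma$-field that records which triangle of $\cT_k$ contains each sample point. Given $\cF_k$, the points are independent, and a point in $Q$ has law $\mu|_Q/\mu(Q)$. With $\zeta:=\mu_n-\mu_n'$, the measure $\E[\zeta\,|\,\cF_k]$ therefore has density
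\[
r_k:=\sum_{Q\in\cT_k}\frac{\zeta(Q)}{\mu(Q)}\,\rho\,1_Q .
\]
The sources on level $k$ are
\[
f_k:=r_{k+1}-r_k,\qquad g_Q:=(P_{k+1}f_k)|_Q,\quad Q\in\cT_k .
\]
Given $\cF_k$, the restrictions $f_k|_Q$ are centered and independent, and each has integral zero. Thus $g_Q\in W_Q$, where $W_Q$ is the space of functions on $Q$ that are constant on each subdomain and have integral zero.

\subsection{Interface discretization and coupling}

Let $Q\in\cT_k$ and let $A$ be a constant symmetric positive definite conductivity.

\subsubsection{Coupling through the flux}

The mortar space $\Lambda_Q$ consists of one constant normal flux for each edge between two subdomains of $Q$. The normal flux on $\partial Q$ is zero. For $\lambda\in\Lambda_Q$, let $\cR\lambda$ be the lowest order Raviart--Thomas field with these normal components. On each subdomain it is the flux of the Neumann problem with data $\lambda$ and a constant source, in analogy with the extension operator of \cite{BGHY2}. For $g\in W_Q$ we define
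\begin{equation}\label{eq:mortar}
\lambda_A(g):=\operatorname{argmin}\big\{(A^{-1}\cR\lambda,\cR\lambda)_Q:\ \lambda\in\Lambda_Q,\ \nabla\cdot\cR\lambda=g\big\}.
\end{equation}
The minimizer exists, is unique, and is linear in $g$. On a subdomain $\omega$ with barycenter $x_\omega$,
\begin{equation}\label{eq:RT}
\cR\lambda_A(g)-P_{k+1}\cR\lambda_A(g)=\tfrac12\,g\,(x-x_\omega).
\end{equation}

The rest of the source is resolved inside the subdomains. For a connected Lipschitz domain $G$, let $\cB_G$ be Bogovski\u{\i}'s operator \cite[Section~III.3]{Galdi}. It is a bounded linear right inverse of the divergence, from the functions in $L^3(G)$ with integral zero to $W^{1,3}_0(G)^2\subset L^\infty(G)^2$. On triangles we define it by scaling from $\cT_0$, so that $\sup|\cB_\omega f|\lesssim\operatorname{diam}(\omega)\sup_\omega|f|$. The local flux
\begin{equation}\label{eq:uQ}
\bu_Q:=\cR\lambda_A(g_Q)+\sum_{\omega\subset Q}\cB_\omega(f_k-g_Q),
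\end{equation}
extended by zero, satisfies $\nabla\cdot\bu_Q=f_k1_Q$ on $\R^2$ for every choice of $A$.

\subsubsection{Coupling through the pressure}

Let $S_Q$ be the space of continuous functions that are affine on each subdomain of $Q$ and vanish on $\partial Q$. For $g\in W_Q$, define $\Phi_Ag\in S_Q$ by
\begin{equation}\label{eq:pressure}
(A\nabla\Phi_Ag,\nabla\psi)_Q=(g,\psi)_Q,\qquad\forall\psi\in S_Q .
\end{equation}

\subsection{Controlled flux-mortar method}\label{sub:method}

To an invertible matrix $\theta$ we assign a conductivity $A(\theta)$ and a linear map $V_\theta$ from $W_Q$ to piecewise constant fields. There are two variants:
\begin{subequations}
\begin{align}
&\text{flux variant, for }\theta\in\cS_1: & A(\theta)&:=\theta^2, & V_\theta g&:=P_{k+1}\cR\lambda_{A(\theta)}(g),\\
&\text{pressure variant}: & A(\theta)&:=|\det\theta|^{1/2}(\theta\theta^T)^{-1}, & V_\theta g&:=\nabla\Phi_{A(\theta)}g .
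\end{align}
\end{subequations}
Fix a simple control $\theta$, independent of $n$, with values in $\cS_1$ in the flux variant. For $k=1,\dots,L$ and $x\in Q\in\cT_k$, we define recursively
\begin{equation}\label{eq:recursion}
\theta_k(x):=\theta\big(k/L,B^n(\cdot,x)\big),\qquad
\xi_k:=a_n^{-1}\rho_1^{-1/2}\,\theta_k^{-1}V_{\theta_k}g_Q,\qquad
B^n(t,x):=\sum_{1\le k\le tL}\xi_k(x).
\end{equation}
The recursion is explicit, because $\theta_k$ depends only on $\xi_1,\dots,\xi_{k-1}$. By induction, $\theta_k$ is $\cF_k$-measurable and piecewise constant on $\cT_k$, while $\xi_k$ is $\cF_{k+1}$-measurable and piecewise constant on $\cT_{k+1}$. We write
\[
Y_k:=\sum_{i=1}^k\theta_i\xi_i=(\theta\cdot B^n)(k/L),\qquad Y_0:=0 .
\]

In the flux variant we use $A=A(\theta_k)$ in \eqref{eq:uQ} and add a coarse flux:
\begin{equation}\label{eq:u}
\bu:=\cB_\Omega r_1+\sum_{k=1}^L\sum_{Q\in\cT_k}\bu_Q,\qquad\text{so that}\qquad\nabla\cdot\bu=r_{L+1}\ \text{ on }\R^2 .
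\end{equation}
In the pressure variant we record the normalized local energies
\begin{equation}\label{eq:ek}
e_k|_Q:=a_n^{-2}\rho_1^{-1}|Q|^{-1}\big(g_Q,\Phi_{A(\theta_k)}g_Q\big)_Q\ge0 .
\end{equation}
The global pressure requires a stopping rule and is assembled in Section~\ref{ssub:lower}.

\section{Convergence analysis}\label{sec:analysis}

We first study a single level and then show that $B^n$ converges to Brownian motion. After choosing the controls, we bound the cost from above and from below.

\subsection{Local estimates}

The first lemma is deterministic.

\begin{lemma}\label{lem:local}
Fix a matrix $\theta$ as in Section~\ref{sub:method} and let $A=A(\theta)$. Let $(g_i)$ be an $L^2(Q)$-orthonormal basis of $W_Q$. In both variants, as $M\to\infty$ and uniformly in $Q$,
\begin{equation}\label{eq:cov}
\frac1{\ell|Q|}\sum_i\int_QV_\theta g_i\otimes V_\theta g_i\to\theta\theta^T .
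\end{equation}
In the pressure variant we also have
\begin{equation}\label{eq:energy}
\frac1{\ell|Q|}\sum_i(g_i,\Phi_Ag_i)_Q\to2|\det\theta|^{1/2}.
\end{equation}
Moreover, for all $g\in W_Q$,
\begin{equation}\label{eq:stab}
\sup_Q|V_\theta g|\lesssim M\|g\|_Q,\qquad (g,\Phi_Ag)_Q\lesssim|Q|\,\|g\|_Q^2 .
\end{equation}
\end{lemma}

\begin{proof}
The statements are invariant under translations and dilations with positive or negative ratio. We may thus assume that $Q$ is one of the finitely many triangles of $\cT_0$. We write $P=P_1$ and omit the subscript $Q$ on norms and inner products.

For a symmetric positive definite matrix $H$, let $G_H^D$ and $G_H^N$ be the inverses of $-\nabla\cdot H\nabla$ on $Q$ with Dirichlet and Neumann conditions. The latter acts on functions with integral zero. We claim that for both operators
\begin{equation}\label{eq:trace}
\frac1{\ell|Q|}\sum_i(g_i,G_Hg_i)\to\frac2{\sqrt{\det H}} .
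\end{equation}
Let $0<\gamma_1\le\gamma_2\le\dots$ be the nonzero eigenvalues of $-\nabla\cdot H\nabla$, with orthonormal eigenfunctions $\psi_j$. Weyl's law \cite[Chapter~VI]{CH}, after the change of variables $x\mapsto H^{-1/2}x$, gives $\gamma_j\sim4\pi j\sqrt{\det H}/|Q|$. Hence
\[
\sum_{j\le M^2}\gamma_j^{-1}\sim\frac{2\ell|Q|}{\sqrt{\det H}} .
\]
The sum in \eqref{eq:trace} equals $\sum_jc_j/\gamma_j$, where $c_j$ is the squared norm of the projection of $\psi_j$ onto $W_Q$. Since $0\le c_j\le1$ and $\sum_jc_j=M^2-1$, it is at most $\sum_{j\le M^2}\gamma_j^{-1}$. On the other hand,
\[
c_j=1-\|\psi_j-P\psi_j\|^2-|Q|^{-1}(\psi_j,1)^2 .
\]
The second term is $O(\gamma_jM^{-2})$ by the Poincar\'e inequality, and the third terms sum to at most one. So the sum is at least $\sum_{j\le M^2}\gamma_j^{-1}-C$, and \eqref{eq:trace} follows.

Since $Q$ is convex, $\|G_Hg\|_{H^2(Q)}\lesssim\|g\|$ for both boundary conditions \cite[Chapter~3]{Grisvard}. We use this with the standard interpolation estimates \cite{BBF}.

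Consider the flux variant. Let $\bv_H:=-H\nabla G_H^Ng$. If $\nabla\cdot\bv=g$ and $\bv$ has zero normal flux on $\partial Q$, integration by parts gives
\begin{equation}\label{eq:pyth}
(H^{-1}\bv,\bv)=(g,G_H^Ng)+(H^{-1}(\bv-\bv_H),\bv-\bv_H).
\end{equation}
The Raviart--Thomas interpolant of $\bv_A$ is admissible in \eqref{eq:mortar}, and its $L^2$-distance to $\bv_A$ is at most $CM^{-1}\|g\|$. By \eqref{eq:RT} and orthogonality, replacing $\cR\lambda_A(g)$ by its projection $V_\theta g$ changes the left side of \eqref{eq:pyth} by $O(M^{-2})\|g\|^2$. Therefore
\begin{equation}\label{eq:squeeze}
\begin{aligned}
(A^{-1}V_\theta g,V_\theta g)&\le(g,G_A^Ng)+CM^{-2}\|g\|^2,\\
(H^{-1}V_\theta g,V_\theta g)&\ge(g,G_H^Ng)-C_HM^{-2}\|g\|^2\qquad\text{for every }H .
\end{aligned}
\end{equation}
We sum over the $M^2-1$ basis functions and apply \eqref{eq:trace}. The matrices in \eqref{eq:cov} are then bounded, and every limit point $\Sigma$ satisfies $H:\Sigma\ge2\sqrt{\det H}$ for all $H$, with equality at $H=A^{-1}$. Differentiating in $H$ at this point gives $\Sigma=A/\sqrt{\det A}=\theta\theta^T$.

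Consider the pressure variant, in which $\det A=|\det\theta|^{-1}$. Galerkin orthogonality and the $H^2$ bound give
\[
0\le(g,G_A^Dg)-(g,\Phi_Ag)\lesssim M^{-2}\|g\|^2,
\]
so \eqref{eq:energy} follows from \eqref{eq:trace}. Furthermore,
\[
(AV_\theta g,V_\theta g)=(g,\Phi_Ag),\qquad 2(g,\Phi_Ag)-(HV_\theta g,V_\theta g)\le(g,G_H^Dg)\quad\text{for every }H .
\]
The matrices in \eqref{eq:cov} are again bounded. Every limit point satisfies $H:\Sigma+2(\det H)^{-1/2}\ge4(\det A)^{-1/2}$, with equality at $H=A$. Differentiation gives $\Sigma=A^{-1}/\sqrt{\det A}=\theta\theta^T$.

Finally, $(g,G_Ag)\lesssim\|g\|^2$. This gives the second bound in \eqref{eq:stab}, and also $\|V_\theta g\|\lesssim\|g\|$ in both variants. The first bound follows because $V_\theta g$ is constant on sets of area $|Q|M^{-2}$.
\end{proof}

The second lemma shows that the sources have nearly the covariance of white noise. For a quadratic form $\mathfrak a$ on $W_Q$, let $\tr\mathfrak a:=\sum_i\mathfrak a(g_i)$.

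\begin{lemma}\label{lem:source}
Let $m\ge2$ and $Q\in\cT_k$. Then
\begin{equation}\label{eq:moments}
\big\|\sup\nolimits_Q|r_k|\big\|_{L^m}\lesssim M^kn^{-1/2}\quad(k\le L+1),\qquad
\big\|\,\|g_Q\|_Q\big\|_{L^m}\lesssim Mn^{-1/2}\quad(k\le L).
\end{equation}
For $1\le k\le L$ there are $\cF_k$-measurable functions $\cE_k\ge0$, piecewise constant on $\cT_k$, such that
\begin{equation}\label{eq:white}
\Big|\E[\mathfrak a(g_Q)\,|\,\cF_k]-\frac{s\rho_1}{n}\tr\mathfrak a\Big|\le\cE_k\,\frac{s\rho_1}{n}\tr\mathfrak a\qquad\text{on }Q
\end{equation}
for every $\cF_k$-measurable nonnegative quadratic form $\mathfrak a$ on $W_Q$. They satisfy
\begin{equation}\label{eq:consistency}
\|\cE_k(x)\|_{L^m}\lesssim1,\qquad\frac1L\sum_{k=1}^L\E\int_\Omega\cE_k\to0 .
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{eq:L}, $n|Q|\gtrsim(\log n)^d$ for $k\le L+1$. The moment bounds for binomial variables then give $\|\zeta(Q)\|_{L^m}\lesssim(|Q|/n)^{1/2}$. This is the first bound in \eqref{eq:moments}. The second follows from the first, on levels $k$ and $k+1$, by Minkowski's inequality.

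Let $N_Q$ be the total number of points of the $s$ samples in $Q$, and set
\[
\tau_Q:=\frac{N_Q}{sn|Q|\rho_1},\qquad\delta_Q:=\max_Q\Big|\frac{\rho_{k+1}}{\rho_k}-1\Big|,\qquad\cE_k|_Q:=|\tau_Q-1|+\delta_Q\tau_Q .
\]
For $w\in W_Q$, the variable $(g_Q,w)_Q$ is $\int_Qw\,d\zeta$ minus its conditional mean. Hence
\[
\E[(g_Q,w)_Q^2\,|\,\cF_k]=\frac{N_Q}{n^2|Q|}\min_{c\in\R}\int_Q(w-c)^2\frac{\rho_{k+1}}{\rho_k}.
\]
Since $w$ has integral zero, this lies between $(1\pm\delta_Q)\tau_Q\,s\rho_1n^{-1}\|w\|_Q^2$. Diagonalizing $\mathfrak a$ gives \eqref{eq:white}.

The variable $\tau_Q$ has bounded moments, mean $\rho_k/\rho_1$, and variance $O((\log n)^{-d})$. Since $\|\rho_k-\rho_1\|_\Omega\to0$ uniformly in $k$, the term $|\tau_Q-1|$ satisfies \eqref{eq:consistency}. The numbers $\delta_Q$ are deterministic and bounded, and by orthogonality
\[
\sum_{k=1}^L\sum_{Q\in\cT_k}|Q|\delta_Q^2\lesssim M^2\sum_{k=1}^L\|\rho_{k+1}-\rho_k\|_\Omega^2\le M^2\|\rho\|^2_\Omega=o(L).
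\]
So the term $\delta_Q\tau_Q$ satisfies \eqref{eq:consistency} as well.
\end{proof}

Let $Q_k(x)$ be the triangle of $\cT_k$ that contains $x$. The bounds \eqref{eq:stab} and \eqref{eq:moments} imply
\begin{equation}\label{eq:small}
\big\|\sup\nolimits_{Q_k(x)}|\xi_k|\big\|_{L^m}\lesssim M^2L^{-1/2},\qquad\|e_k(x)\|_{L^2}\lesssim M^2L^{-1}.
\end{equation}

\subsection{Invariance principle}

We use two classical results on martingale differences $\eta_k$, where $\eta_k$ is $\cG_{k+1}$-measurable and $\E[\eta_k|\cG_k]=0$. The first is the Burkholder--Rosenthal inequality \cite[Chapter~2]{HH}: for $m\ge2$,
\begin{equation}\label{eq:BR}
\E\max_j\Big|\sum_{k\le j}\eta_k\Big|^m\lesssim\E\Big(\sum_k\E[|\eta_k|^2\,|\,\cG_k]\Big)^{m/2}+\sum_k\E|\eta_k|^m\lesssim\Big(\sum_k\|\eta_k\|_{L^m}^2\Big)^{m/2}.
\end{equation}
The second is the functional central limit theorem for triangular arrays \cite[Theorem~VIII.3.33]{JS}. It assumes that $\sum_{k\le L}\E|\eta_k|^4\to0$ and that $\sum_{k\le tL}\E[\eta_k\otimes\eta_k|\cG_k]\to tI$ in probability for each $t\in[0,1]$. Then $\sum_{k\le tL}\eta_k$ converges in law, in the Skorokhod space, to standard Brownian motion.

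Let $J_n:=\int_\Omega\rho_1^{1-p/2}$, which tends to $J$, and define the probability density $w_n:=\rho_1^{1-p/2}/J_n$.

\begin{lemma}\label{lem:clt}
Let $\Psi$ be a measurable function of a path, bounded by a polynomial in its supremum norm, and continuous for the uniform topology at almost every Brownian path. In both variants,
\begin{equation}\label{eq:clt}
\int_\Omega\Psi(B^n(\cdot,x))\,w_n(x)\,dx\to\E\Psi(B)\qquad\text{in }L^2(\Prob),
\end{equation}
and $\E\|\xi_k\|_\Omega^2\lesssim L^{-1}$. In the pressure variant, with $D$ from \eqref{eq:D},
\begin{equation}\label{eq:lln}
\E\int_\Omega\Big|\sum_{k=1}^Le_k-D(B^n)\Big|\to0 .
\end{equation}
\end{lemma}

\begin{proof}
Let $x,x'$ be random points with density $w_n$, independent of each other and of the samples. Let $\cG_k$ be generated by $\cF_k$, $Q_k(x)$, and $Q_k(x')$. The density $w_n$ is piecewise constant on $\cT_1$. So, given $\cG_k$ with $k\ge1$, the two points are independent and uniform in their triangles. The vectors $\eta_k:=(\xi_k(x),\xi_k(x'))\in\R^4$ are martingale differences.

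We apply \eqref{eq:white} to the forms $\mathfrak a(g)=|Q|^{-1}\int_Q(z\cdot\theta_k^{-1}V_{\theta_k}g)^2$ with $z\in\R^2$. Together with \eqref{eq:cov} and \eqref{eq:an}, this gives
\begin{equation}\label{eq:condcov}
\big|L\,\E[\xi_k(x)\otimes\xi_k(x)\,|\,\cG_k]-I\big|\lesssim\cE_k(x)+o(1).
\end{equation}
The term $o(1)$ is deterministic and uniform in $k$, because the control takes finitely many values. In particular $\E\|\xi_k\|_\Omega^2\lesssim L^{-1}$.

The event $Q_1(x)\ne Q_1(x')$ has probability tending to one. On this event, $\xi_k(x)$ and $\xi_k(x')$ are conditionally uncorrelated for every $k$, since they use sources in different triangles. By \eqref{eq:consistency} and \eqref{eq:small}, the central limit theorem applies to $\eta_k$. Thus $B^n(\cdot,x)$ and $B^n(\cdot,x')$ converge jointly to two independent Brownian motions.

The first inequality in \eqref{eq:BR}, with \eqref{eq:condcov}, \eqref{eq:consistency}, and \eqref{eq:small}, gives
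\[
\E\sup_t|B^n(t,x)|^m\lesssim1+M^{2m}L^{1-m/2}\lesssim1\qquad\text{for }m>2 .
\]
Skorokhod convergence to a continuous path is uniform, so the continuous mapping theorem and uniform integrability yield
\[
\E\Psi(B^n(\cdot,x))\to\E\Psi(B),\qquad\E\big[\Psi(B^n(\cdot,x))\Psi(B^n(\cdot,x'))\big]\to(\E\Psi(B))^2 .
\]
These are the first two moments of the integral in \eqref{eq:clt}, which proves \eqref{eq:clt}.

For \eqref{eq:lln}, we combine \eqref{eq:white} with \eqref{eq:energy} to get
\[
\big|L\,\E[e_k\,|\,\cF_k]-2|\det\theta_k|^{1/2}\big|\lesssim\cE_k+o(1).
\]
At each fixed point, the martingale $\sum_k(e_k-\E[e_k|\cF_k])$ has $L^2$-norm $O(M^2L^{-1/2})$ by \eqref{eq:small}. The sum $2L^{-1}\sum_k|\det\theta_k|^{1/2}$ differs from $D(B^n)$ by $O(N/L)$. The claim now follows from \eqref{eq:consistency}.
\end{proof}

\subsection{Choice of the controls}

Elementary controls, evaluated on $B$, are dense among the predictable processes in $L^m(dt\otimes\Prob)$ for $m<\infty$. Each function $\theta^l$ can in turn be approximated in $L^m$, for the law of the increments, by a function that is constant on finitely many boxes and on the complement of their union. Its values can be taken in the range of $\theta^l$, or can be perturbed to be invertible. Hence simple controls are dense as well.

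\begin{lemma}\label{lem:primal}
For every $\eps>0$ there is a simple control $\sigma$ with values in $\cS_1$ such that $(\E|(\sigma\cdot B)(1)|_c^p)^{1/p}\le\kappa_p+\eps$.
\end{lemma}

\begin{proof}
Take a nearly optimal process in \eqref{eq:kappa} and approximate it in $L^{\max(p,2)}$ by an elementary control. The nearest point projection onto $\cS$ is a contraction, so we may assume that this control $\sigma$ has values in $\cS$. By the Burkholder--Davis--Gundy inequality it is still nearly optimal.

We now reduce the determinants to one, successively for $l=1,\dots,N$. Let $a:=\sqrt{\det\sigma^l}\ge1$, which is a function of $\Delta_1,\dots,\Delta_{l-1}$. Let $\Delta'$ be a copy of $\Delta_l$ independent of $B$. Replacing $\Delta_l$ by $(\Delta_l+\sqrt{a^2-1}\,\Delta')/a$ leaves the joint law of the increments unchanged. We make this replacement everywhere in $\sum_i\sigma^i\Delta_i$ and average the sum over $\Delta'$. By Jensen's inequality the cost does not increase.

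The result is the integral of a new elementary control. The matrices with index $i<l$ are unchanged, and $\sigma^l$ becomes $\sigma^l/a\in\cS_1$. The later matrices are replaced by averages, which lie in the convex set $\cS$. After $N$ steps all values lie in $\cS_1$. A final approximation makes the control simple.
\end{proof}

The next lemma is the reason why the upper and lower bounds coincide.

\begin{lemma}\label{lem:dual}
For every $\eps>0$ there are a number $R\ge1$, with $R=1$ if $p=1$, and a simple control $\theta$ with the following property. Let
\[
\chi(b):=\chi_0\big(\sup\nolimits_t|(\theta\cdot b)(t)|_*\big),
\]
where $\chi_0$ equals one on $[0,R]$, vanishes on $[R+\eps,\infty)$, and is affine in between. Then
\begin{subequations}
\begin{align}
&\E[\chi(B)D(B)]\ge\kappa_p-\eps,\label{eq:dual1}\\
&\E\big[\chi(B)\,|(\theta\cdot B)(1)|_*^q+(1-\chi(B))(R+2\eps)^q\big]\le1+\eps\qquad\text{if }p>1.\label{eq:dual2}
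\end{align}
\end{subequations}
\end{lemma}

\begin{proof}
The integrals $Z=\int_0^1\sigma\,dB$ in \eqref{eq:kappa} form a convex subset $\mathcal C$ of $L^p$ over the Wiener space, at distance $\kappa_p$ from the origin. By the Hahn--Banach theorem there is a random vector $Y$ with $\|\,|Y|_*\|_{L^q}\le1$ and $\E[Y\cdot Z]\ge\kappa_p$ for all $Z\in\mathcal C$. The map $Z(B)\mapsto-Z(-B)$ preserves $\mathcal C$. We may thus replace $Y$ by $\frac12(Y(B)-Y(-B))$ and assume $\E Y=0$.

Since $q>1$, the martingale representation theorem gives $Y=\int_0^1\vartheta\,dB$, where $(\int_0^1|\vartheta|^2dt)^{1/2}$ lies in $L^q$ if $q<\infty$, and in $L^2$ if $q=\infty$. Consequently
\[
\E\int_0^1\vartheta_t:\sigma_t\,dt\ge\kappa_p\qquad\text{for all }\sigma\text{ admissible in \eqref{eq:kappa}} .
\]
Choose $\sigma_t$ to minimize $\vartheta_t:\sigma$ among the first $j$ terms of a dense sequence in $\cS$, and let $j\to\infty$. Monotone convergence gives $\E\int_0^1\inf_{\sigma\in\cS}(\vartheta_t:\sigma)\,dt\ge\kappa_p$.

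Let $\vartheta^{\rm sym}$ be the symmetric part of $\vartheta$. If it has a negative eigenvalue, the infimum is $-\infty$. Otherwise the infimum is $2\sqrt{\det\vartheta^{\rm sym}}$. Since $\det\vartheta=\det\vartheta^{\rm sym}+\frac14(\vartheta_{12}-\vartheta_{21})^2$, we conclude that
\begin{equation}\label{eq:nogap}
2\,\E\int_0^1|\det\vartheta_t|^{1/2}\,dt\ge\kappa_p .
\end{equation}

If $p=1$, the martingale $\int_0^t\vartheta\,dB$ stays in the unit ball of $|\cdot|_*$. If $p>1$, we set $\vartheta$ to zero after the norm of this martingale first reaches $R$. For large $R$ the left side of \eqref{eq:nogap} remains at least $\kappa_p-\eps/2$, and the $L^q$-norm of the terminal value remains at most one. In both cases the martingale is now bounded by $R$, so $\vartheta\in L^2(dt\otimes\Prob)$.

Let simple controls $\theta$ tend to $\vartheta$ in this space. By Doob's inequality the integrals converge uniformly in time, in probability, so $\chi(B)\to1$ in probability. The function $|\det|^{1/2}$ is continuous with linear growth, so $D(B)\to2\int_0^1|\det\vartheta|^{1/2}dt$ in $L^1$. The integrand in \eqref{eq:dual2} is bounded by $(R+2\eps)^q$. Hence both inequalities hold for a sufficiently close approximation.
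\end{proof}

\subsection{Cost estimates}

\subsubsection{Upper bound}

\begin{theorem}\label{thm:upper}
The positive part of $a_n^{-1}W_p(\mu_n,\mu_n')-\kappa_pJ^{1/p}$ tends to zero in $L^p$.
\end{theorem}

\begin{proof}
We use the flux variant with $d=\frac12$ and the control $\sigma$ of Lemma~\ref{lem:primal}. By \eqref{eq:RT}, \eqref{eq:uQ}, and \eqref{eq:recursion}, the flux \eqref{eq:u} can be written as
\[
\bu=a_n\rho_1^{1/2}Y_L+\cB_\Omega r_1+\sum_{k=1}^L\bz_k,\qquad
\bz_k|_\omega:=\tfrac12g_Q\,(x-x_\omega)+\cB_\omega(f_k-g_Q),
\]
where $\omega$ is a subdomain of $Q\in\cT_k$. The field $\bz_k$ is a deterministic linear function of $f_k$. So, for fixed $x$, the vectors $\bz_k(x)$ are martingale differences. By \eqref{eq:moments},
\[
\|\bz_k(x)\|_{L^m}\lesssim M^{-k-1}\big\|\sup\nolimits_\omega|f_k|\big\|_{L^m}\lesssim n^{-1/2},\qquad
\|(\cB_\Omega r_1)(x)\|_{L^m}\lesssim M^3n^{-1/2}.
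\]
Inequality \eqref{eq:BR} now gives, for every $m\ge2$,
\begin{equation}\label{eq:remainder}
\big\|\bu(x)-a_n\rho_1^{1/2}Y_L(x)\big\|_{L^m}\lesssim(M^3+\sqrt L)\,n^{-1/2}=o(a_n).
\end{equation}
By Lemma~\ref{lem:clt}, $Y_L$ is bounded in every $L^m(\Prob\otimes dx)$, and hence so is $a_n^{-1}\bu$.

Let $\alpha$ and $\beta$ be the densities of $\E[\mu_n|\cF_{L+1}]$ and $\E[\mu_n'|\cF_{L+1}]$, so that $\nabla\cdot\bu=\alpha-\beta$. Moving mass within the triangles of $\cT_{L+1}$ shows that
\[
W_p(\mu_n,\alpha)+W_p(\mu_n',\beta)\lesssim M^{-L-1}\le M(\log n)^{1/4}n^{-1/2}=o(a_n).
\]
Since $n|Q|\to\infty$ for these triangles, $\alpha-\rho$ and $\beta-\rho$ tend to zero in $L^2(\Prob\otimes dx)$.

The densities $\alpha$ and $\beta$ may vanish on some triangles, so we mix them with $\rho$. For $0<\delta<1$ let $\alpha^\delta:=(1-\delta)\alpha+\delta\rho$, and define $\beta^\delta$ likewise. Let $\bu^\alpha$ be the flux \eqref{eq:u} for the single sample $(X_i)$ and the constant control $I$. It satisfies $\nabla\cdot\bu^\alpha=\alpha-\rho$. Applying \eqref{eq:BB} to the flux $\delta\bu^\alpha$ gives
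\[
W_p(\alpha,\alpha^\delta)\le\int_0^1\delta\,(t\delta)^{1/p-1}dt\,\Big(\int_\Omega|\bu^\alpha|_c^p\rho^{1-p}\Big)^{1/p}.
\]
Thus $\|W_p(\alpha,\alpha^\delta)\|_{L^p}\le C\delta^{1/p}a_n$, with $C$ independent of $\delta$ and $\sigma$. The same bound holds for $\beta$.

Finally, \eqref{eq:BB} with the flux $(1-\delta)\bu$ gives
\[
a_n^{-p}W_p(\alpha^\delta,\beta^\delta)^p\le T_n:=\int_\Omega|a_n^{-1}\bu|_c^p\,\big((1-\delta)\min(\alpha,\beta)+\delta\rho\big)^{1-p}.
\]
For fixed $\delta$ the weight in $T_n$ is bounded, and its difference from $\rho_1^{1-p}$ tends to zero in measure for $\Prob\otimes dx$. By \eqref{eq:remainder}, the moment bounds, and \eqref{eq:clt}, we obtain in $L^1(\Prob)$
\[
T_n=J_n\int_\Omega|Y_L|_c^p\,w_n+o(1)\to J\,\E|(\sigma\cdot B)(1)|_c^p\le J(\kappa_p+\eps)^p .
\]
Hence $T_n^{1/p}$ converges in $L^p$. We apply the triangle inequality for $W_p$, let $n\to\infty$, and then let $\eps,\delta\to0$.
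\end{proof}

\subsubsection{Lower bound}\label{ssub:lower}

\begin{theorem}\label{thm:lower}
We have $\liminf_{n\to\infty}a_n^{-1}\|W_p(\mu_n,\mu_n')\|_{L^p}\ge\kappa_pJ^{1/p}$.
\end{theorem}

\begin{proof}
We use the pressure variant with $d=2$ and with $\eps$, $R$, $\theta$, $\chi$ from Lemma~\ref{lem:dual}. By \eqref{eq:an}, the change of $d$ does not affect the asymptotics of $a_n$.

\emph{The pressure.} Call $Q\in\cT_k$ \emph{active} if, for each $1\le i\le k$, the bound $|Y_i|_*\le R+2\eps$ holds throughout the triangle of $\cT_i$ that contains $Q$. This event belongs to $\cF_{k+1}$. Define
\[
\varphi_k:=a_n^{-1}\rho_1^{-p/2}\,\Phi_{A(\theta_k)}g_Q\quad\text{on active }Q\in\cT_k,\qquad
\varphi_k:=0\quad\text{elsewhere in }\R^2,\qquad\varphi:=\sum_{k=1}^L\varphi_k .
\]
The function $\varphi$ is continuous on $\R^2$ and affine on each triangle of $\cT_{L+1}$. The levels that are active at a point form an initial segment $1,\dots,k(x)$, possibly empty. With $\hat Y(x):=Y_{k(x)}(x)$, we therefore have
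\begin{equation}\label{eq:lip}
\nabla\varphi=\rho_1^{(1-p)/2}\,\hat Y,\qquad|\hat Y|_*\le R+2\eps\qquad\text{in }\Omega .
\end{equation}

By \eqref{eq:small} with $m=4$, the bound $\max_k\sup_{Q_k(x)}|\theta_k\xi_k|_*\le\eps$ holds outside a set of $(\Prob\otimes dx)$-measure $O(M^8/L)=o(1)$. Suppose that it holds and that $\chi(B^n(\cdot,x))>0$. Then $|Y_{k-1}(x)|_*<R+\eps$ for all $k$. Since $Y_{k-1}$ is constant on $Q_k(x)$, all levels are active at $x$. Thus
\begin{equation}\label{eq:active}
\chi(B^n(\cdot,x))>0\ \Longrightarrow\ k(x)=L,\qquad\text{outside a set of measure }o(1).
\end{equation}

\emph{The pairing with the samples.} Since $\varphi_k$ is $\cF_{k+1}$-measurable,
\[
\E\int\varphi_k\,d\zeta=\E(\varphi_k,r_{k+1})_\Omega
=\E(\varphi_k,P_{k+1}f_k)_\Omega+\E(\varphi_k-P_{k+1}\varphi_k,f_k)_\Omega+\E(\varphi_k,r_k)_\Omega .
\]
We bound the second term by the Poincar\'e inequality on $\cT_{k+1}$ and the third by the Friedrichs inequality on $\cT_k$. Lemma~\ref{lem:clt} gives $\E\|\nabla\varphi_k\|_\Omega^2\lesssim L^{-1}$. With \eqref{eq:moments}, the two terms are bounded in absolute value by a multiple of
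\[
\E\Big[\|\nabla\varphi_k\|_\Omega\big(M^{-k-1}\|f_k\|_\Omega+M^{-k}\|r_k\|_\Omega\big)\Big]\lesssim(Ln)^{-1/2}.
\]
Their sum over $k$ is $O(\sqrt{L/n})=o(a_n)$. By \eqref{eq:ek}, the first terms add up to
\[
a_nJ_n\,\E\int_\Omega\sum_{k\le k(x)}e_k(x)\,w_n(x)\,dx .
\]
Here $e_k\ge0$ and $D$ is bounded. So \eqref{eq:active}, \eqref{eq:lln}, \eqref{eq:clt}, and \eqref{eq:dual1} imply
\begin{equation}\label{eq:gain}
\liminf_{n\to\infty}a_n^{-1}\,\E\int\varphi\,d\zeta\ge J\,\E[\chi(B)D(B)]\ge J(\kappa_p-\eps).
\end{equation}

\emph{The case $p=1$.} By \eqref{eq:lip}, $\varphi$ is $(1+2\eps)$-Lipschitz on $\R^2$ for the norm $|\cdot|_c$. Hence $\int\varphi\,d\zeta\le(1+2\eps)W_1(\mu_n,\mu_n')$. The claim follows from \eqref{eq:gain} as $\eps\to0$.

\emph{The case $p>1$.} Let $\pi$ be an optimal coupling of $\mu_n$ and $\mu_n'$. Let $\mathcal D$ be the set of pairs of points that lie in different triangles of $\cT_{L+1}$. By \eqref{eq:lip},
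\[
\varphi(x)-\varphi(x')\le\big(|\nabla\varphi(x')|_*+C\,1_{\mathcal D}(x,x')\big)\,|x-x'|_c .
\]
H\"older's inequality then gives
\begin{equation}\label{eq:holder}
\E\int\varphi\,d\zeta\le\|W_p(\mu_n,\mu_n')\|_{L^p}\bigg[\Big(\E\int|\nabla\varphi|_*^q\,d\mu_n'\Big)^{1/q}+C\big(\E\,\pi(\mathcal D)\big)^{1/q}\bigg].
\end{equation}
Since $d=2$, we have $a_n=o(M^{-L-1})$. Choose $h_n$ with $a_n=o(h_n)$ and $h_n=o(M^{-L-1})$. If $(x,x')\in\mathcal D$, then either $|x-x'|>h_n$, or $x'$ is within distance $h_n$ of an edge of $\cT_{L+1}$. Theorem~\ref{thm:upper} and the identity $\E\mu_n'=\mu$ yield
\[
\E\,\pi(\mathcal D)\lesssim(a_n/h_n)^p+h_nM^{L+1}\to0 .
\]

The function $|\nabla\varphi|_*^q$ is bounded and piecewise constant on $\cT_{L+1}$, and $\sum_{Q\in\cT_{L+1}}\E|\mu_n'(Q)-\mu(Q)|\to0$. We may therefore replace $d\mu_n'$ by $\rho\,dx$, and then by $\rho_1\,dx$, at the price of $o(1)$. Since $(1-p)q=-p$, we obtain
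\[
\E\int|\nabla\varphi|_*^q\,d\mu_n'=J_n\,\E\int_\Omega|\hat Y|_*^q\,w_n+o(1)\le J(1+\eps)+o(1).
\]
The last step uses \eqref{eq:clt} and \eqref{eq:dual2}, together with the bound
\[
|\hat Y|_*^q\le\chi(B^n)|Y_L|_*^q+(1-\chi(B^n))(R+2\eps)^q,
\]
which holds outside the exceptional set in \eqref{eq:active}. We insert these estimates and \eqref{eq:gain} into \eqref{eq:holder} and let $\eps\to0$.
\end{proof}

The two bounds give the main result.

\begin{theorem}\label{thm:main}
Let $\mu=\rho\,dx$ satisfy \eqref{eq:rho} on a bounded, connected Lipschitz polygon $\Omega$. For every norm $|\cdot|_c$, every $1\le p<\infty$, and $s\in\{1,2\}$,
\[
\sqrt{\frac{n}{\log n}}\;W_p(\mu_n,\mu_n')\ \longrightarrow\ \kappa_p\sqrt{\frac{s}{8\pi}}\,\Big(\int_\Omega\rho^{1-p/2}\Big)^{1/p}\qquad\text{in }L^p(\Prob),
\]
where $\kappa_p$ is defined in \eqref{eq:kappa}.
\end{theorem}

\begin{proof}
Let $Z_n:=a_n^{-1}W_p(\mu_n,\mu_n')$ and $z:=\kappa_pJ^{1/p}$. By Theorem~\ref{thm:upper}, $Z_n-\min(Z_n,z)\to0$ in $L^p$. By Theorem~\ref{thm:lower}, the nonnegative variable $z^p-\min(Z_n,z)^p$ then has mean tending to zero. Hence $Z_n\to z$ in $L^p$, and \eqref{eq:an} completes the proof.
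\end{proof}

\section{Extension to general distributions}\label{sec:general}

For $p=1$ the assumptions on $\mu$ can be relaxed, because $W_1(\alpha,\beta)=\|\alpha-\beta\|_{KR}$, where $\|\cdot\|_{KR}$ is the norm dual to the Lipschitz seminorm. For a probability measure $\nu$ and independent points $X_i$ with law $\nu$, let
\[
F_m(\nu):=\E\Big\|\sum_{i=1}^m(\delta_{X_i}-\nu)\Big\|_{KR}.
\]
This quantity is nondecreasing in $m$ by Jensen's inequality. We use the following uniform bound \cite{T92,BL}. If $\nu$ is supported in a square of side $h$, then
\begin{equation}\label{eq:uniform}
F_m(\nu)\le Ch\sqrt{m\log(m+1)},
\end{equation}
where $C$ depends only on the norm.

\begin{theorem}\label{thm:general}
Let $\mu$ be any compactly supported probability measure on $\R^2$, and let $\rho$ be the density of its absolutely continuous part. For every norm and $s\in\{1,2\}$,
\[
\sqrt{\frac{n}{\log n}}\;W_1(\mu_n,\mu_n')\ \longrightarrow\ \kappa_1\sqrt{\frac{s}{8\pi}}\int_{\R^2}\sqrt\rho\qquad\text{in }L^1(\Prob).
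\]
\end{theorem}

\begin{proof}
All measures below are supported in the closure of a fixed square $\Omega$. Suppose that $\mu=(1-\delta)\nu_0+\delta\nu_1$ and $\tilde\mu=(1-\delta)\nu_0+\delta\nu_2$. We couple their samples by marking each index independently with probability $\delta$. Unmarked points are common and have law $\nu_0$. Marked points have laws $\nu_1$ and $\nu_2$, respectively. If $N$ indices are marked, then
\[
n(\mu_n-\mu)-n(\tilde\mu_n-\tilde\mu)=\sum_{i\text{ marked}}\big[(\delta_{X_i}-\nu_1)-(\delta_{\tilde X_i}-\nu_2)\big]+(N-n\delta)(\nu_1-\nu_2).
\]
Doing this for each of the $s$ samples, we find
\begin{equation}\label{eq:coupling}
n\,\E\big|W_1(\mu_n,\mu_n')-W_1(\tilde\mu_n,\tilde\mu_n')\big|\le C\big(\E F_N(\nu_1)+\E F_N(\nu_2)+\sqrt n\big),
\end{equation}
where $C$ depends only on $\Omega$ and the norm.

First let $\mu$ be absolutely continuous. Choose $\tilde\mu$ satisfying \eqref{eq:rho} at a small total variation distance $\delta$ from $\mu$. The two measures have the above form. By \eqref{eq:uniform}, the right side of \eqref{eq:coupling} is at most $C(\sqrt{\delta n\log(n+1)}+\sqrt n)$. The map $\rho\mapsto\int_\Omega\sqrt\rho$ is continuous in $L^1(\Omega)$. So the claim follows from Theorem~\ref{thm:main} as $\delta\to0$.

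Next let $\nu$ be singular. Partition the plane into dyadic squares $Q$ of side $h$. Conditioning on the number of points in each square and applying \eqref{eq:uniform} there, we obtain
\[
F_n(\nu)\le C\sqrt{n\log(n+1)}\sum_Qh\sqrt{\nu(Q)}+C_h\sqrt n .
\]
The last term accounts for the fluctuations of these numbers. The sum equals $\int\sqrt{\nu^h}$, where $\nu^h:=\sum_Q\nu(Q)h^{-2}1_Q$. As $h\to0$, the functions $\sqrt{\nu^h}$ tend to zero almost everywhere, are bounded in $L^2$, and have supports in a fixed bounded set. Hence the sum tends to zero, and $F_n(\nu)=o(\sqrt{n\log n})$.

Finally, let $\mu=(1-\delta)\nu_0+\delta\nu_1$ be the Lebesgue decomposition, with $\nu_1$ singular. Let $\nu_2$ be uniform on a square of side $h$. Then $\tilde\mu$ has a density $\tilde\rho$, and $|\int\sqrt{\tilde\rho}-\int\sqrt\rho|\le h$. Since $F_N\le F_n$, the right side of \eqref{eq:coupling} is at most $(Ch+o(1))\sqrt{n\log n}$. We apply the absolutely continuous case to $\tilde\mu$ and let $h\to0$.
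\end{proof}

\section{Evaluation of the constant}\label{sec:constant}

In this section $|\cdot|_c$ is the Euclidean norm. The Bellman equation of \eqref{eq:kappa} is the parabolic Monge--Amp\`ere equation
\begin{equation}\label{eq:MA}
\partial_\tau U=\sqrt{\det\nabla^2U}.
\end{equation}
Looking for a solution of the form $U(\tau,z)=\tau^{p/2}y(|z|/\sqrt\tau)$ leads to
\begin{equation}\label{eq:ode}
4y'y''=r\,(py-ry')^2,\qquad y(0)=1,\quad y'(0)=0,\quad y''(0)=p/2 .
\end{equation}

\begin{lemma}\label{lem:ode}
Problem \eqref{eq:ode} has a unique solution that is analytic in $r^2$ near zero. It exists on $[0,\infty)$, and $y'$, $y''$, and $py-ry'$ are positive for $r>0$. In particular, $y(r)/r^p$ decreases to a limit $c_p\ge0$.
\end{lemma}

\begin{proof}
Write $y(r)=v(r^2)$ and $G(t)=pv(t)-2tv'(t)$. After one integration, \eqref{eq:ode} becomes
\[
v'(t)=\frac14\Big(\int_0^1G(tt')^2\,dt'\Big)^{1/2},\qquad v(0)=1 .
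\]
On a small complex disc, the right side is a contraction in the unknown $v'$, among bounded analytic functions close to $p/4$. This gives the local solution.

Let $g:=py-ry'$. Since $((y')^2)'=rg^2/2\ge0$, the function $y'$ stays positive and is nondecreasing. Moreover,
\[
g'=(p-1)y'-\frac{r^2g^2}{4y'}\ge-\frac{r^2g}{4y'}\,g,
\]
so $g$ stays positive by Gronwall's lemma. Hence $y''>0$ and $(y/r^p)'=-g/r^{p+1}<0$. Thus $y$ and $y'<py/r$ cannot blow up, and the solution is global.
\end{proof}

\begin{theorem}\label{thm:ode}
For the Euclidean norm, $c_p>0$ and
\[
\kappa_p^p=\frac1{c_p}=\lim_{r\to\infty}\frac{r^p}{y(r)} .
\]
Moreover, $\kappa_p^p\le\E|B_1|^p=2^{p/2}\Gamma(1+p/2)$, with equality if and only if $p=2$.
\end{theorem}

\begin{proof}
By Lemma~\ref{lem:ode}, the function $U(\tau,z)=\tau^{p/2}y(|z|/\sqrt\tau)$ is smooth for $\tau>0$, has a positive definite Hessian, and solves \eqref{eq:MA}. It satisfies
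\[
c_p|z|^p\le U(\tau,z)\le C(\tau^{p/2}+|z|^p)
\]
and extends continuously to $\tau=0$ with $U(0,z)=c_p|z|^p$.

Let $\sigma$ be admissible in \eqref{eq:kappa} and let $Z_t:=\int_0^t\sigma\,dB$. By It\^o's formula, $U(1-t,Z_t)$ has the drift
\begin{equation}\label{eq:drift}
\tfrac12\,\sigma_t^2:\nabla^2U-\sqrt{\det\nabla^2U}\ \ge0,
\end{equation}
where the sign follows from the inequality of arithmetic and geometric means. Localization and dominated convergence give $c_p\,\E|Z_1|^p\ge U(1,0)=1$. Hence $c_p>0$ and $\kappa_p^p\ge1/c_p$.

For the reverse inequality, consider the feedback $\sigma^*:=(\det\nabla^2U)^{1/4}(\nabla^2U)^{-1/2}\in\cS_1$. It is smooth for $\tau>0$ and makes \eqref{eq:drift} vanish. Solve $dZ_t=\sigma^*(1-t,Z_t)\,dB_t$ with $Z_0=0$, up to the first time $T$ at which $t=1-\delta$ or $|Z_t|=1/\delta$. After $T$, use $\sigma=I$. This control is admissible, and
\[
c_p\,\E|Z_T|^p\le\E U(1-T,Z_T)=1 .
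\]
In particular $\Prob(T<1-\delta)\le\delta^p/c_p$, so $\|B_1-B_T\|_{L^p}\to0$ as $\delta\to0$. Since $Z_1=Z_T+B_1-B_T$, we obtain $\kappa_p^p\le1/c_p$.

The control $\sigma=I$ gives $\kappa_p^p\le\E|B_1|^p$. If equality holds, then \eqref{eq:drift} vanishes for $\sigma=I$ along Brownian paths, and hence everywhere. The Hessian of $U$ is then a multiple of the identity, so $y''=y'/r$ and $y=1+pr^2/4$. Since $0<c_p<\infty$, this forces $p=2$. For $p=2$ the solution is $y=1+r^2/2$, and equality holds.
\end{proof}

By the equivalence of norms, it follows that $\kappa_p>0$ for every norm. For $p=2$ and the Euclidean norm we have $\kappa_2^2=2$, and Theorem~\ref{thm:main} gives $\E W_2^2\sim s|\Omega|\log n/(4\pi n)$. This agrees with \cite{AST,AGT}.

For $p=1$, Theorems~\ref{thm:main} and~\ref{thm:ode} give \eqref{eq:intro}. An approximate integration of \eqref{eq:ode} yields $\kappa_1\approx1.205$, so that $\kappa_1/\sqrt{4\pi}\approx0.340$. The isotropic control gives the larger value $1/\sqrt8\approx0.354$. The decimal value of $\kappa_1$ is not certified and is not used in any proof.

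\section{Conclusions}\label{sec:conclusions}

We applied the flux-mortar construction recursively, with local conductivities chosen from the flux on the coarser scales (Section~\ref{sec:method}). This construction and its dual give matching bounds for the cost of planar random matching (Section~\ref{sec:analysis}). The constant in the theorem of Ajtai, Koml\'os, and Tusn\'ady therefore exists, for every norm and every power $1\le p<\infty$. For $p=1$ the limit depends on a compactly supported law only through $\int\sqrt\rho$ (Section~\ref{sec:general}). For the Euclidean norm it is determined by the equation \eqref{eq:ode} (Section~\ref{sec:constant}).

The analysis gives no rate of convergence. It also does not cover $p=\infty$, where the cost has a different order, or densities that degenerate when $p>1$. We leave these questions open.

\end{document}
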